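\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A dimension gap for unit Hausdorff density]
{A dimension gap for sets of unit Hausdorff density in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A longstanding conjecture asserts that if a subset of a metric space has
positive and finite $\cH^\alpha$ measure and density one almost everywhere,
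then $\alpha$ is an integer and the set is $\alpha$-rectifiable. We prove it
in every metric space for $\alpha<\alpha_0$, where $\alpha_0\approx1.395$
solves $3^\alpha=2^\alpha+2$. For $1<\alpha<\alpha_0$ we show that the lower
density is almost everywhere bounded by an explicit constant less than one,
which depends only on $\alpha$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The relation between densities and rectifiability is one of the oldest themes
of Geometric Measure Theory. Suppose that $E\subset\R^n$ satisfies
$0<\cH^\alpha(E)<\infty$ and
\begin{equation}\label{eq:unit}
\lim_{r\to0^+}\frac{\cH^\alpha(E\cap B(x,r))}{(2r)^\alpha}=1
\qquad\text{for $\cH^\alpha$-a.e. } x\in E .
\end{equation}
Then $\alpha$ is an integer and $E$ is $\alpha$-rectifiable, by the work of
Besicovitch \cite{Bes38}, Marstrand \cite{Mar61,Mar64} and Mattila
\cite{Mat75}. By \cite{Mar64} and Preiss' theorem \cite{Pre87}, it is even
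enough that the limit exists and is positive and finite.

Condition \eqref{eq:unit} is meaningful in any metric space, and Kirchheim
\cite{Kir94} proved that rectifiable sets of finite measure always satisfy
it. The converse, including the assertion that $\alpha$ is an integer, is a
longstanding conjecture, which we call the \emph{density conjecture}. We refer
to \cite{JM22} for this formulation and to \cite[Chapter~7]{Mat23} for
background. In metric spaces the value of the limit is essential: for every
$\alpha>1$, the real line with the distance $|s-t|^{1/\alpha}$ has constant
density $2^{1-\alpha}$.

Several results are known when the ambient space has additional structure.
Julia and Merlo \cite{JM22} proved the conjecture in homogeneous groups with a
smooth-box norm, and Wilson \cite{Wil23} studied finite dimensional strictly
convex normed spaces. Integrality of the exponent was obtained by Lorent
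\cite{Lor07} for polytope norms and $\alpha\le2$, by Del Nin and Merlo
\cite{DM25} for all norms in the plane, and by Chousionis and Tyson
\cite{CT15} for the Kor\'anyi distance on the Heisenberg group. Bate, Hyde and
Schul \cite{BHS26} have characterized uniform rectifiability of Ahlfors
$2$-regular geodesic planes by a density condition.

In an arbitrary metric space the range $\alpha<1$ is elementary, and the case
$\alpha=1$ is a theorem of Preiss and Ti\v ser \cite{PT92}. Their proof relies
on the rectifiability of continua of finite length. We know of no published
result that decides the conjecture in all metric spaces for an exponent
$\alpha>1$.

Our main result does so for an interval of exponents. The function
\begin{equation}\label{eq:kappa}
\kappa(\alpha)=\Big(\frac23\Big)^{\alpha}+2\Big(\frac13\Big)^{\alpha}-1
\end{equation}
is strictly decreasing, with $\kappa(1)=1/3$ and $\kappa(2)=-1/3$. We denote
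its zero by $\alpha_0$, so that $3^{\alpha_0}=2^{\alpha_0}+2$ and
$\alpha_0\approx1.395$. We also set
\begin{equation}\label{eq:sigma}
\sigma(\alpha)=
\begin{cases}
2^{\alpha-1}&\text{if } 0<\alpha<1,\\[.4em]
\Big(1+\dfrac{(\alpha-1)\,\kappa(\alpha)^2}{32}\Big)^{-1}
&\text{if } 1<\alpha<\alpha_0 .
\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $0<\alpha<\alpha_0$ with $\alpha\ne1$. Let $X$ be a metric space and let
$E\subset X$ satisfy $\cH^\alpha(E)<\infty$. Then
\[
\liminf_{r\to0^+}\frac{\cH^\alpha(E\cap B(x,r))}{(2r)^\alpha}
\le\sigma(\alpha)<1\qquad\text{for $\cH^\alpha$-a.e. } x\in E .
\]
\end{theorem}

The new part of the theorem is the range $1<\alpha<\alpha_0$. The case
$\alpha<1$ is included for completeness. As $\alpha\to1^+$, the defect
$1-\sigma(\alpha)$ is comparable to $\alpha-1$, and this order is optimal, see
Example~\ref{ex:snowflake}. Together with the one dimensional theory, the
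theorem gives the density conjecture below $\alpha_0$.

\begin{corollary}\label{cor:main}
Let $0<\alpha<\alpha_0$, let $X$ be a metric space and let $E\subset X$
satisfy $0<\cH^\alpha(E)<\infty$. The following are equivalent.
\begin{enumerate}[label=(\roman*),itemsep=.3em]
\item The set $E$ satisfies \eqref{eq:unit}.
\item We have $\alpha=1$ and $E$ is $1$-rectifiable.
\end{enumerate}
\end{corollary}

This is a partial solution of the conjecture: we prove nothing for
$\alpha\ge\alpha_0$, and we do not claim that $\alpha_0$ is a natural
threshold.

The proof starts from a classical observation. If the lower density is close
to one, then small balls almost maximize the measure among sets of the same
diameter. Comparing balls with other sets is the basis of the arguments in
\cite{Bes38,Mar61,Mat75,JM22}. Beyond dimension one, those arguments use the
geometry of the ambient space to extract information from the comparison.

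Here we use only the triangle inequality. Testing with a union of three balls
excludes a family of nearly isosceles triangles (Lemma~\ref{lem:triangle}). We
apply this at the two scales $r$ and $2r$, and deduce that a thin shell around
a sphere of radius $r$ is, up to a small error, the union of two sets of
diameter at most $2r$ (Lemma~\ref{lem:split}). Adding the heavier of these
sets to the ball inside the shell gives a set of diameter at most $2r$. Since
$t\mapsto t^\alpha$ is strictly convex, this set has too much measure.

Section~\ref{sec:basic} fixes the notation and states the known results that
we use. Section~\ref{sec:technical} contains a localization lemma and two
numerical inequalities. The density estimate on shells is proved in
Section~\ref{sec:density}, and Theorem~\ref{thm:main} and
Corollary~\ref{cor:main} are deduced in Section~\ref{sec:main}.

\section{Basic facts on Hausdorff densities}\label{sec:basic}

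\subsection{Hausdorff measure and densities}

Throughout, $(X,d)$ is a metric space, $B(x,r)$ is the open ball with center
$x$ and radius $r$, and $\alpha>0$. By a \emph{Borel measure} we mean an outer
measure for which Borel sets are measurable.

\begin{definition}
The \emph{$\alpha$-dimensional Hausdorff measure} of $E\subset X$ is
\[
\cH^\alpha(E)=\sup_{\delta>0}\,\inf\Big\{\sum_i(\diam A_i)^\alpha:
E\subset\bigcup_iA_i,\ \diam A_i\le\delta\Big\},
\]
where the covers are countable. The \emph{lower density} of $E$ at $x$ is
\[
\Theta_*^\alpha(E,x)=\liminf_{r\to0^+}
\frac{\cH^\alpha(E\cap B(x,r))}{(2r)^\alpha}.
\]
\end{definition}

Closed balls give the same densities. The Hausdorff measure of a subset of $E$
is the same whether it is computed in $X$ or in the metric space $E$. We may
therefore take $X=E$, and no measurability assumption on $E$ is needed. A
metric space of finite $\cH^\alpha$ measure is separable.

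The two assertions of the next lemma are standard, see \cite[2.10.18]{Fed69}
for the first and \cite[2.10.19(4)]{Fed69} for the second.

\begin{lemma}\label{lem:federer}
Suppose that $\cH^\alpha(X)<\infty$.
\begin{enumerate}[label=(\roman*),itemsep=.3em]
\item For $\cH^\alpha$-a.e.\ $x\in X$,
\[
\lim_{\delta\to0^+}\sup\Big\{\frac{\cH^\alpha(A)}{(\diam A)^\alpha}:
x\in A\subset X,\ 0<\diam A<\delta\Big\}\le1 .
\]
\item If $F\subset X$ is a Borel set, then for $\cH^\alpha$-a.e.\ $x\in F$,
\[
\lim_{r\to0^+}r^{-\alpha}\,\cH^\alpha(B(x,r)\setminus F)=0 .
\]
\end{enumerate}
\end{lemma}

In (i) one may equivalently consider only closed sets $A$, since taking the
closure preserves the diameter.

\begin{example}\label{ex:snowflake}
Let $\alpha>1$ and let $X=\R$ with $d(s,t)=|s-t|^{1/\alpha}$. Then
$\cH^\alpha$ is the Lebesgue measure $\cL^1$, and $B(x,r)$ is an interval of
length $2r^\alpha$. Thus $E=(0,1)$ has density $2^{1-\alpha}$ at each of its
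points. Since $1-2^{1-\alpha}\le(\alpha-1)\log2$, no admissible constant in
Theorem~\ref{thm:main} can be smaller than $1-(\alpha-1)\log 2$.
\end{example}

\subsection{The one dimensional case}

\begin{definition}
A set $E\subset X$ is \emph{$1$-rectifiable} if $\cH^1$-almost all of $E$ is
covered by countably many Lipschitz images of subsets of $\R$.
\end{definition}

The following theorem is needed only for Corollary~\ref{cor:main}. Part (i) is
due to Kirchheim \cite{Kir94}, and part (ii) to Preiss and Ti\v ser
\cite{PT92}.

\begin{theorem}\label{thm:one}
Let $E$ be a metric space with $\cH^1(E)<\infty$.
\begin{enumerate}[label=(\roman*),itemsep=.3em]
\item If $E$ is $1$-rectifiable, then \eqref{eq:unit} holds with $\alpha=1$.
\item If $\Theta^1_*(E,x)>(2+\sqrt{46})/12$ for $\cH^1$-a.e.\ $x\in E$, then
$E$ is $1$-rectifiable.
\end{enumerate}
\end{theorem}

\section{Technical preliminaries}\label{sec:technical}

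\subsection{Localization}

We first turn the asymptotic bounds into bounds that hold uniformly below a
fixed scale.

\begin{definition}\label{def:controlled}
Let $\mu$ be a Borel measure on $X$ and let $m,M,r_0>0$. We say that
$F\subset X$ is \emph{$(m,M,r_0)$-controlled} if every $y\in F$ satisfies
\begin{align}
\mu(B(y,t))&\ge m\,t^\alpha
&&\text{for all } 0<t<r_0,\label{eq:lower}\\
\mu(A)&\le M\Big(\frac{\diam A}{2}\Big)^\alpha
&&\text{for all $A\subset X$ with $y\in A$ and } \diam A<r_0.\label{eq:upper}
\end{align}
\end{definition}

\begin{lemma}\label{lem:localize}
Suppose that $\cH^\alpha(X)<\infty$ and set $\mu=2^{-\alpha}\cH^\alpha$. Let
$m>0$ be such that $\{x:\Theta_*^\alpha(X,x)>m\}$ has positive measure, and
let $\ep>0$. Then there are $r_0>0$ and a closed $(m,1+\ep,r_0)$-controlled
set $F$ with $\mu(F)>0$. Moreover, there are $x\in F$ and $0<r<r_0/4$ such
that
\begin{equation}\label{eq:dense}
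\mu(B(x,2r)\setminus F)\le\ep\,r^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge1$, let $F_j$ be the set of all $y\in X$ that satisfy
\eqref{eq:lower} and \eqref{eq:upper} with $M=1+\ep$ and $r_0=1/j$. We check
that $F_j$ is closed. Let $y_n\in F_j$ converge to $y$. If $0<s<t<r_0$, then
$B(y_n,s)\subset B(y,t)$ for large $n$, so $\mu(B(y,t))\ge ms^\alpha$. Letting
$s\to t$ gives \eqref{eq:lower} at $y$. If $y\in A$ and $\diam A<r_0$, then
$\diam(A\cup\{y_n\})\to\diam A$. Applying \eqref{eq:upper} at $y_n$ to
$A\cup\{y_n\}$ and passing to the limit gives \eqref{eq:upper} at $y$.

Points have measure zero. Hence, by Lemma~\ref{lem:federer}(i), the sets $F_j$
cover almost all of $\{x:\Theta_*^\alpha(X,x)>m\}$. One of them has positive
measure, and we call it $F$. The last assertion follows from
Lemma~\ref{lem:federer}(ii).
\end{proof}

\subsection{The width of the shell}

\begin{lemma}\label{lem:constants}
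Let $1<\alpha<\alpha_0$ and $h=\kappa(\alpha)/4$. Then $0<h<1/12$ and
\begin{align}
\Big(\frac23-h\Big)^\alpha+2\Big(\frac13\Big)^\alpha
&\ge\frac1{\sigma(\alpha)},\label{eq:three}\\
\frac{(1+h)^\alpha+(1-h)^\alpha}{2}
&\ge\frac1{\sigma(\alpha)}.\label{eq:convex}
\end{align}
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(\alpha)$. We have $0<\kappa<1/3$ and $1<\alpha<2$. The
function $t\mapsto t^\alpha$ is $2$-Lipschitz on $[0,1]$, so the left hand
side of \eqref{eq:three} is at least
\[
1+\kappa-2h=1+\frac\kappa2\ge1+\frac{(\alpha-1)\kappa^2}{32}.
\]
For $1<\alpha<2$ all binomial coefficients $\binom{\alpha}{2j}$ are positive.
Hence the left hand side of \eqref{eq:convex} equals
\[
\sum_{j\ge0}\binom{\alpha}{2j}h^{2j}\ge1+\frac{\alpha(\alpha-1)}2\,h^2
\ge1+\frac{(\alpha-1)\kappa^2}{32}.\qedhere
\]
\end{proof}

\section{Density estimate on thin shells}\label{sec:density}

In this section $1<\alpha<\alpha_0$, the number $h$ is as in
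Lemma~\ref{lem:constants}, and $\mu$ is any Borel measure on $X$. The goal is
Theorem~\ref{thm:estimate}, which shows that the constants $m$ and $M$ of
Definition~\ref{def:controlled} cannot be too close.

\begin{definition}\label{def:triangle}
Let $\rho>0$. A \emph{$\rho$-triangle} is a triple $(p,y,z)$ of points of $X$
such that
\[
d(p,y),\,d(p,z)\in[(1-h)\rho,(1+h)\rho]\qquad\text{and}\qquad
\frac23\,\rho\le d(y,z)\le\frac43\,\rho .
\]
\end{definition}

\begin{lemma}\label{lem:triangle}
Let $F$ be $(m,M,r_0)$-controlled, with $m>\sigma(\alpha)M$. Then $F$ contains
no $\rho$-triangle with $2\rho<r_0$.
\end{lemma}

\begin{proof}
Suppose that $(p,y,z)$ is such a triangle, and consider
\[
A=B\big(p,(\tfrac23-h)\rho\big)\cup B\big(y,\tfrac13\rho\big)
\cup B\big(z,\tfrac13\rho\big).
\]
For any two of these open balls, the sum of the radii is at most the distance
between the centers. The balls are therefore disjoint, and \eqref{eq:lower}
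and \eqref{eq:three} give
\[
\mu(A)\ge m\Big[\Big(\frac23-h\Big)^\alpha+2\Big(\frac13\Big)^\alpha\Big]
\rho^\alpha\ge\frac{m}{\sigma(\alpha)}\,\rho^\alpha>M\rho^\alpha .
\]
On the other hand, $\diam A\le2\rho$. Indeed, each of the three balls has
diameter at most $4\rho/3$. A point of the first ball and a point of one of
the other two are at distance at most
\[
(\tfrac23-h)\rho+(1+h)\rho+\tfrac13\rho=2\rho .
\]
A point of the second ball and a point of the third are at distance at most
$\frac13\rho+\frac43\rho+\frac13\rho=2\rho$. Since $p\in A\cap F$, the bound
\eqref{eq:upper} yields $\mu(A)\le M\rho^\alpha$, a contradiction.
\end{proof}

The next lemma does not involve the measure.

\begin{lemma}\label{lem:split}
Let $F\subset X$, $x\in F$ and $r>0$. Suppose that $F$ contains no
$r$-triangle and no $2r$-triangle. Then the shell
\[
T=\{y\in F:(1-h)r\le d(x,y)<(1+h)r\}
\]
is the union of two sets of diameter at most $2r$.
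\end{lemma}

\begin{proof}
If $y,z\in T$, then $(x,y,z)$ is not an $r$-triangle, hence
\begin{equation}\label{eq:window}
d(y,z)\notin\big[\tfrac23r,\tfrac43r\big].
\end{equation}
For $y,z\in T$ we write $y\sim z$ if $d(y,z)<2r/3$. If $y\sim w$ and
$w\sim z$, then $d(y,z)<4r/3$, and \eqref{eq:window} gives $y\sim z$. Thus
$\sim$ is an equivalence relation on $T$. We denote the class of $y$ by
$c(y)$.

We say that $p,y\in T$ are \emph{opposite} if $d(p,y)>2r$. Opposite points lie
in different classes. We claim that
\begin{equation}\label{eq:claim}
\text{if $y,z\in T$ are both opposite to $p\in T$, then } y\sim z .
\end{equation}
All distances in $T$ are less than $2(1+h)r$. In particular,
\[
d(p,y),\,d(p,z)\in[2r,2(1+h)r]\qquad\text{and}\qquad d(y,z)<\tfrac83r .
\]
Since $(p,y,z)$ is not a $2r$-triangle, we must have $d(y,z)<4r/3$. Then
\eqref{eq:window} proves \eqref{eq:claim}.

Let $T'$ be the set of points of $T$ that are opposite to at least one point
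of $T$. By \eqref{eq:claim}, for $y\in T'$ the points opposite to $y$ all lie
in one class, which we denote by $c^*(y)$. We fix a total order on the set of
classes and define
\[
T_1=\{y\in T':c(y)<c^*(y)\},\qquad T_2=T\setminus T_1 .
\]
If $y$ and $z$ are opposite, then $c^*(y)=c(z)$, $c^*(z)=c(y)$ and
$c(y)\ne c(z)$. Hence exactly one of $y$ and $z$ belongs to $T_1$. Neither
$T_1$ nor $T_2$ contains a pair of opposite points, so both have diameter at
most $2r$.
\end{proof}

\begin{theorem}\label{thm:estimate}
Let $1<\alpha<\alpha_0$ and let $F$ be $(m,M,r_0)$-controlled. Let $x\in F$,
$0<r<r_0/4$ and $\ep\ge0$ satisfy $\mu(B(x,2r)\setminus F)\le\ep\,r^\alpha$.
Then
\[
m\le\sigma(\alpha)\,(M+\ep).
\]
\end{theorem}

\begin{proof}
We may assume that $m>\sigma(\alpha)M$. Since $4r<r_0$,
Lemma~\ref{lem:triangle} shows that $F$ contains no $r$-triangle and no
$2r$-triangle. Let $T=T_1\cup T_2$ be the decomposition given by
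Lemma~\ref{lem:split}, and set
\[
B_\pm=B(x,(1\pm h)r),\qquad A_i=B_-\cup T_i\quad\text{for } i=1,2 .
\]
The sets $B_-$ and $T_i$ have diameter at most $2r$. A point of $B_-$ and a
point of $T_i$ are at distance less than $(1-h)r+(1+h)r=2r$. Therefore
$\diam A_i\le2r$. The ball $B_-$ is measurable, is disjoint from $T$ and
contains the point $x\in F$. Hence \eqref{eq:upper} gives
\begin{equation}\label{eq:competitor}
\mu(B_-)+\mu(T_i)=\mu(A_i)\le Mr^\alpha\qquad\text{for } i=1,2 .
\end{equation}
The inclusion $B_+\subset B_-\cup T_1\cup T_2\cup(B(x,2r)\setminus F)$ implies
\[
\mu(B_+)\le\mu(B_-)+\mu(T_1)+\mu(T_2)+\ep\,r^\alpha .
\]
Adding $\mu(B_-)$ to both sides and using \eqref{eq:competitor}, we obtain
\[
\mu(B_+)+\mu(B_-)\le(2M+\ep)\,r^\alpha .
\]
Finally, \eqref{eq:lower} and \eqref{eq:convex} give
\[
\mu(B_+)+\mu(B_-)\ge m\big[(1+h)^\alpha+(1-h)^\alpha\big]r^\alpha
\ge\frac{2m}{\sigma(\alpha)}\,r^\alpha .
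\]
The last two inequalities yield $m\le\sigma(\alpha)(M+\ep/2)$.
\end{proof}

\begin{remark}
Taking $F=X$ and $\ep=0$ gives a statement about uniform measures. Let
$1<\alpha<\alpha_0$, and suppose that $X\neq\emptyset$ and
$\mu(B(y,t))=t^\alpha$ for all $y\in X$ and $0<t<r_0$. Then for every
$M<1/\sigma(\alpha)$ there is a set $A$ with $\diam A<r_0$ and
$\mu(A)>M(\diam A/2)^\alpha$.
\end{remark}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X=E$, and we set $\mu=2^{-\alpha}\cH^\alpha$. If the
conclusion fails, there is $m>\sigma(\alpha)$ such that
$\{x:\Theta_*^\alpha(X,x)>m\}$ has positive measure. We choose $\ep>0$ with
\begin{equation}\label{eq:contra}
m>\sigma(\alpha)\,(1+2\ep),
\end{equation}
and we take $F$, $r_0$, $x$ and $r$ from Lemma~\ref{lem:localize}.

Suppose first that $1<\alpha<\alpha_0$. By \eqref{eq:dense},
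Theorem~\ref{thm:estimate} applies with $M=1+\ep$. It gives
$m\le\sigma(\alpha)(1+2\ep)$, which contradicts \eqref{eq:contra}.

Suppose now that $0<\alpha<1$. The set $F$ is uncountable, because it has
positive measure, and $X$ is separable. Hence there are $y,z\in F$ whose
distance $\rho=d(y,z)$ satisfies $0<2\rho<r_0$. The balls $B(y,\rho/2)$ and
$B(z,\rho/2)$ are disjoint, and their union has diameter at most $2\rho$. From
\eqref{eq:lower} and \eqref{eq:upper} we get
\[
2m\Big(\frac\rho2\Big)^\alpha\le(1+\ep)\,\rho^\alpha .
\]
Thus $m\le2^{\alpha-1}(1+\ep)$, which again contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Assume (i). Since $\cH^\alpha(E)>0$, Theorem~\ref{thm:main} forces $\alpha=1$.
Then $E$ is $1$-rectifiable by Theorem~\ref{thm:one}(ii), because
$(2+\sqrt{46})/12<1$. The implication from (ii) to (i) is
Theorem~\ref{thm:one}(i).
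\end{proof}

\begin{thebibliography}{99}

\bibitem{BHS26}
D.~Bate, M.~Hyde and R.~Schul,
\emph{Uniformly rectifiable metric spaces: weak constant density planes are
UR}, arXiv:2612.24157.

\bibitem{Bes38}
A.~S.~Besicovitch,
\emph{On the fundamental geometrical properties of linearly measurable plane
sets of points (II)}, Math. Ann. \textbf{115} (1938), 296--329.

\bibitem{CT15}
V.~Chousionis and J.~T.~Tyson,
\emph{Marstrand's density theorem in the Heisenberg group},
Bull. Lond. Math. Soc. \textbf{47} (2015), 771--788.

\bibitem{DM25}
G.~Del Nin and A.~Merlo,
\emph{Marstrand's density theorem for arbitrary norms in the plane},
arXiv:2508.15400.

\bibitem{Fed69}
H.~Federer, \emph{Geometric Measure Theory}, Springer, New York, 1969.

\bibitem{JM22}
A.~Julia and A.~Merlo,
\emph{On sets with unit Hausdorff density in homogeneous groups},
arXiv:2203.16471.

\bibitem{Kir94}
B.~Kirchheim,
\emph{Rectifiable metric spaces: local structure and regularity of the
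Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994), 113--123.

\bibitem{Lor07}
A.~Lorent, \emph{A Marstrand theorem for measures with polytope density},
Math. Ann. \textbf{338} (2007), 451--474.

\bibitem{Mar61}
J.~M.~Marstrand, \emph{Hausdorff two-dimensional measure in $3$-space},
Proc. London Math. Soc. (3) \textbf{11} (1961), 91--108.

\bibitem{Mar64}
J.~M.~Marstrand, \emph{The $(\varphi,s)$ regular subsets of $n$-space},
Trans. Amer. Math. Soc. \textbf{113} (1964), 369--392.

\bibitem{Mat75}
P.~Mattila, \emph{Hausdorff $m$ regular and rectifiable sets in $n$-space},
Trans. Amer. Math. Soc. \textbf{205} (1975), 263--274.

\bibitem{Mat23}
P.~Mattila, \emph{Rectifiability: A Survey}, London Math. Soc. Lecture Note
Ser. 483, Cambridge University Press, 2023.

\bibitem{Pre87}
D.~Preiss,
\emph{Geometry of measures in $\R^n$: distribution, rectifiability, and
densities}, Ann. of Math. (2) \textbf{125} (1987), 537--643.

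\bibitem{PT92}
D.~Preiss and J.~Ti\v ser, \emph{On Besicovitch's $\frac12$-problem},
J. London Math. Soc. (2) \textbf{45} (1992), 279--287.

\bibitem{Wil23}
B.~Wilson,
\emph{Density properties of sets in finite-dimensional, strictly convex Banach
spaces}, arXiv:2310.10031.

\end{thebibliography}

\end{document}
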